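# Perverse sheaves and simple modules of double affine Hecke algebras with arbitrary parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig and Yun made a graded double affine Hecke algebra (DAHA) act on a sum of spiral inductions, and Liu proved that the multiplicity spaces are the simple integrable modules. Both results require the parameters to come from a cuspidal local system. We construct such an action and classify the simple integrable modules for all complex parameters, in every affine type. The results also hold for non-degenerate DAHAs with $q$ not a root of unity, including the five-parameter algebra of type $C^\vee C_r$. We also prove a Langlands classification. For graded DAHAs with nonzero parameters, we determine all simple characters from an explicit finite matrix.

## 1. Introduction

### Known results

Vasserot [V] classified simple integrable modules of equal-parameter DAHAs by perverse sheaves. Suzuki [Su] gave an algebraic classification in graded type $A$.

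Lusztig and Yun [LY3] constructed an action of a graded DAHA $\mathbb H_{c,\eta/m}(W^\xi_{\rm aff})$ on a sum of perverse sheaves on a $\mathbb Z/m$-graded Lie algebra. They conjectured that the multiplicity spaces are simple. Liu [Li1] proved this, and showed that one obtains all simple modules of the corresponding block. The multiplicities are computed in [LY2].

To my knowledge, Liu's theorem is the strongest previous result. Its parameters $c_i$ are the integers attached to cuspidal local systems. For a given affine Weyl group it therefore concerns at most countably many lines in the parameter space.

For arbitrary parameters, Liu [Li2] described the blocks of graded DAHAs algebraically, by analogues of quiver Hecke algebras. Geometric realizations with arbitrary parameters are known for ordinary affine Hecke algebras, by Kato [K], Varagnolo–Vasserot [VV] and Antor [A1, A2].

### New results

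Let $H$ be a graded DAHA with arbitrary complex parameters, or a non-degenerate DAHA with arbitrary Hecke parameters and $q$ not a root of unity. The precise statements are in §2.3.

* **Theorem A** constructs an action of $H$ on a sum of spiral inductions, for every block. The multiplicity spaces are exactly the simple integrable modules.
* **Theorem B** parametrizes the same modules by tempered modules of parahoric subalgebras.
* **Theorem C** determines the number and the characters of the simple modules in a block. It covers all graded DAHAs with nonzero parameters, and non-degenerate DAHAs under a stated hypothesis.

Our spiral inductions have constant coefficients and live in characteristic $p$. At the parameters of a non-principal block of [LY3], they realize the same simple modules by different sheaves.

### Sources of the methods

The representations $N_j$ below are those used by Kato and Antor for affine Hecke algebras. The computation of the Ext algebra follows the method of [CG], [VV] and [Sau]. Wall-crossing presentations like ours appear in [We] and [Li2]. Theorem B adapts Langlands' nearest-point argument (see [E]) to an alcove.

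The signed-basis method in Theorem C comes from [L2] and [LY2]. Our use of opposite alcoves imitates the Fourier transform in [L2]. For the relation between weights and characters of ordinary affine Hecke algebras, see [EM] and [Mk].

## 2. Setting and statements

### 2.1. The algebras

Let $E$ be a Euclidean space of dimension $r\ge1$. Let $\Phi\subset E^*$ be an irreducible reduced root system, with weight lattice $P$ and coroot lattice $Q^\vee$. We regard $A_1$ as $C_1$ and $B_2$ as $C_2$. If there are two root lengths, let $p\in\{2,3\}$ be the ratio of their squares. Otherwise let $p$ be any prime.

The affine roots are the functions
$$S=\{\alpha+n:\ \alpha\in\Phi,\ n\in e_\alpha\mathbb Z\}.$$
In the *untwisted* case all $e_\alpha$ equal $1$. In the *twisted* case there are two root lengths, and $e_\alpha$ is $1$ for short roots and $p$ for long roots.

Let $W$ be generated by the reflections $s_a$, $a\in S$. Fix an open alcove $A_0$, with simple roots $a_0,\dots,a_r$ and simple reflections $s_i$. Write $\bar b$ for the linear part of an affine function $b$. Write $b(A)<0$ if $b$ is negative on the alcove $A$.

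We treat two cases together.

* **Graded case.** Here $S$ is untwisted, $\theta(z)=z$, and $\mathcal P=\mathbb C[E_{\mathbb C}]$.
* **$q$-case.** Here $\theta(z)=1-q^z$, where $q^z=e^{hz}$ and $q=e^h$ is not a root of unity. The algebra $\mathcal P$ is spanned by the functions $q^\beta$, $\beta\in P$.

The zeros of $\theta$ are simple and form a subgroup $\Omega\subset\mathbb C$ with $\Omega\cap\mathbb Q=0$. The algebra $\mathcal P$ is the coordinate ring of $Y=E_{\mathbb C}/(\Omega\otimes Q^\vee)$. For $b\in P+\mathbb Q$ and $\mu\in Y$, the value $b(\mu)$ is taken in $\mathbb C/\Omega$.

Nonzero translations in $W$ have no fixed point on $Y$. So stabilizers are finite and embed in the finite Weyl group. Coroots are primitive in $Q^\vee$, so $s_a\mu=\mu$ if and only if $a(\mu)=0$.

Let $G$ be the simply connected group over $\overline{\mathbb F}_p$ with root system $\Phi$, maximal torus $T$ and root subgroups $U_\alpha$. If there are two root lengths, $\mathfrak g=\operatorname{Lie}G$ has a submodule $\mathfrak g_s$ whose nonzero weights are the short roots ([Ho]; see [A1]). Define a list of pairs $(N_j,Z_j)$ as follows.

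* If $S$ is not untwisted of type $C_r$, take one pair for each root length. The module $N_j$ is $\mathfrak g$ if there is one length. Otherwise it is $\mathfrak g_s$ for the short roots and $\mathfrak g/\mathfrak g_s$ for the long roots. Put $Z_j=e_\alpha\mathbb Z$, for $\alpha$ of that length.
* If $S$ is untwisted of type $C_r$, let $N$ be the standard module of $\mathrm{Sp}_{2r}$. Take $(\wedge^2N,\mathbb Z)$ if $r\ge2$. Also take each of $(N,\mathbb Z)$ and $(N,\frac12+\mathbb Z)$, once in the graded case and twice in the $q$-case.

Put $\Sigma_j=\{\beta+n:\beta\text{ a weight of }N_j,\ n\in Z_j\}$. Each nonconstant $b\in\Sigma_j$ equals $a$ or $a/2$ for a unique $a\in S$, and the weight space $N_j(\bar b)$ is a line.

Choose **arbitrary** numbers $k_j\in\mathbb C$, and set
$$\gamma_a=\frac1{\theta(a)}\prod_j\ \prod_{b\in\Sigma_j\cap\{a,a/2\}}\theta(b-k_j),\qquad \sigma_i=\gamma_{-a_i}(s_i-1).$$
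Let $H\subset\mathbb C(Y)\rtimes W$ be the algebra generated by $\mathcal P$ and the $\sigma_i$. These are the usual DAHAs, as we now recall.

In the graded case, $\gamma_{-a_i}$ is a nonzero constant times $(a_i+\kappa_i)/a_i$, where $\kappa_i$ is $k_j$ or $2k_j$. The operators $T_i=s_i+\kappa_ia_i^{-1}(s_i-1)$ satisfy the Coxeter relations [L1], and
$$T_if-s_i(f)T_i=-\kappa_i\,\frac{f-s_i(f)}{a_i}\qquad(f\in\mathcal P).$$
Every function $\kappa$ that is constant on conjugate simple reflections occurs. Every irreducible affine reflection group comes from an untwisted $S$, and rescaling roots only rescales parameters. So we obtain every graded DAHA with $\delta=1$. Those of [LY3] have $\kappa_i=c_i\eta/m$, up to this rescaling.

In the $q$-case, $\gamma_{-a}$ is a nonzero constant times
$$\frac{1-tq^a}{1-q^a}\qquad\text{or}\qquad\frac{(1-tq^{a/2})(1-t'q^{a/2})}{1-q^a},$$
where $t,t'$ are among the arbitrary nonzero numbers $q^{k_j}$. Suitable elements $T_i\in\mathbb C+\mathbb C^\times\sigma_i$ are therefore the Demazure–Lusztig–Noumi operators. They satisfy the braid and quadratic relations [Mac, §4.3]. Thus $H$ is Cherednik's DAHA for the lattice $P$ and the non-extended group $W$, or Sahi's algebra of type $C^\vee C_r$ [Sa].

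In both cases we have the standard PBW properties. The element $T_w$ is a $\mathbb C(Y)$-combination of the $u\le w$, with nonzero coefficient at $w$, and
$$H=\bigoplus_{w\in W}T_w\mathcal P,\qquad fT_w\in T_w\,w^{-1}(f)+\sum_{u<w}T_u\mathcal P\quad(f\in\mathcal P).\tag{1}$$

An $H$-module $M$ is *integrable* if $\mathcal P$ acts locally finitely. It is then the direct sum of its generalized weight spaces $M_\mu$. Let $\mathcal O_\lambda$ be the category of integrable modules with weights in $W\lambda$. By (1), every simple integrable module lies in some $\mathcal O_\lambda$.

### 2.2. Spiral inductions

Fix $\lambda\in Y$. Put $\Gamma=\operatorname{Stab}_W(\lambda)$ and $S_0=\{a\in S:a(\lambda)=0\}$. Let $G_\lambda\subset G$ be generated by the $U_{\bar a}$, $a\in S_0$, and the preimage of $\Gamma$ in $N_G(T)$. Put
$$V=\bigoplus_j\ \bigoplus_{b\in\Sigma_j,\ b(\lambda)=k_j}N_j(\bar b)\ \subset\ \bigoplus_jN_j .$$
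For each $j$, a linear part $\bar b$ occurs at most once, because $\Omega\cap\mathbb Q=0$.

For an alcove $A$, let $V_A$ be the sum of the terms with $b(A)<0$. Let $\mathsf B_A$ be generated by $T$ and the $U_{\bar a}$ with $a\in S_0$ and $a(A)<0$. The pair $(\mathsf B_A,V_A)$ is called the *type* of $A$. There are finitely many types.

By Lemma 1 below, $X_A=G_\lambda\times^{\mathsf B_A}V_A$ is smooth and the action map $\mathrm{pr}_A:X_A\to V$ is projective. Fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Put $d_A=\dim X_A$, and define
$$I_A=(\mathrm{pr}_A)_*\mathbb C[d_A]\in D^b_{G_\lambda}(V),\qquad \mathbb I_\lambda=\bigoplus_{A\bmod\Gamma}{}^p\!H(I_A),$$
where ${}^p\!H=\bigoplus_n{}^p\!H^n$ is total perverse cohomology.

By the decomposition theorem [BBD, BL], each $I_A$ is a sum of shifts of simple equivariant perverse sheaves. Let $\mathfrak S_\lambda$ be the finite set of simple perverse sheaves that occur.

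Let $\mathcal C$ be the graded category whose objects are the alcoves, with morphisms from $A$ to $B$ given by
$$\mathcal C_{BA}=\operatorname{Ext}^*_{G_\lambda}(I_A,I_B).$$
The ring $R=\operatorname{Sym}E^*_{\mathbb C}=H^*_{G_\lambda}(X_A)$ acts on $I_A$. Its linear forms have degree $2$. A *nilpotent $\mathcal C$-module* is a linear functor from $\mathcal C$ to ungraded vector spaces in which every vector is killed by a power of the augmentation ideal $R_+$.

### 2.3. The theorems

**Theorem A.** *For all parameters $k_j$ and all $\lambda\in Y$, the following hold.*

1. *$\mathcal O_\lambda$ is equivalent to the category of nilpotent $\mathcal C$-modules.*
2. *$H$ acts on $\mathbb I_\lambda$. Each element of $H$ maps each summand into finitely many summands.*
3. *The map $\mathcal S\mapsto L_{\mathcal S}=\operatorname{Hom}(\mathcal S,\mathbb I_\lambda)$ is a bijection from $\mathfrak S_\lambda$ to the isomorphism classes of simple modules in $\mathcal O_\lambda$. Moreover,*
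$$(L_{\mathcal S})_{w^{-1}\lambda}=\operatorname{Hom}(\mathcal S,{}^p\!H(I_{wA_0})).$$
4. *For $\xi\in V$, the space $\bigoplus_{A\bmod\Gamma}H^*(\mathrm{pr}_A^{-1}(\xi))$ is an $H$-module of finite length. The multiplicity of $L_{\mathcal S}$ in it is $\sum_n\dim H^n(\mathcal S_\xi)$.*

For the second theorem, fix a $\mathbb Q$-linear map $\rho:\mathbb C\to\mathbb R$ with $\rho(1)=1$ and $\rho(\Omega)=0$. In the graded case one may take the real part. Tensoring with $Q^\vee$ gives a $W$-equivariant map $\rho:Y\to E$.

For $y\in\overline{A_0}$, let $W_y$ be its stabilizer and put $H_y=\bigoplus_{w\in W_y}T_w\mathcal P$. This is a graded or ordinary affine Hecke algebra. A finite-dimensional $H_y$-module is *$y$-tempered* if all its weights $\mu$ satisfy
$$\rho(\mu)\in y-\sum_{i:\,a_i(y)=0}\mathbb R_{\ge0}\,\bar a_i^\vee.\tag{2}$$
This is the usual temperedness condition, with $y$ as the origin.

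**Theorem B.** *Let the parameters be arbitrary. If $y\in\overline{A_0}$ and $M$ is a simple $y$-tempered $H_y$-module, then $H\otimes_{H_y}M$ has a unique simple quotient $L(y,M)$. Every simple integrable $H$-module is isomorphic to $L(y,M)$ for a unique $y$ and a unique isomorphism class of $M$.*

For the third theorem we need some combinatorics. For $a\in S$ put
$$m(a)=\#\{(j,b):b\in\Sigma_j\cap\{a,a/2\},\ b(\lambda)=k_j\}.$$
Put $\omega(a)=m(a)-1$ if $a\in S_0$, and $\omega(a)=m(a)$ otherwise. For alcoves $B,C$ put
$$\deg(B,C)=\sum_{a:\ a(B)<0<a(C)}\big(\omega(a)+\omega(-a)\big).$$

Let $\mathcal Z=\mathbb Z[v^{\pm1}]$, and let $\mathbf K$ be the free $\mathcal Z$-module on $\mathfrak S_\lambda$. A sum of shifts of these sheaves has a class in $\mathbf K$, with $[\mathcal S[-n]]=v^n\mathcal S$. The bar involution fixes each $\mathcal S$ and inverts $v$. Define a $\mathcal Z$-bilinear form by
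$$(\mathcal S,\mathcal S')=\sum_n\dim\operatorname{Ext}^n_{G_\lambda}(\mathcal S,\mathcal S')\,v^n.$$
Put $\Gamma_A=\{g\in\Gamma:V_{gA}=V_A\}$. For a finite Coxeter group $\Gamma'$ with $n$ reflections, put $[\Gamma']=v^{-n}\sum_{g\in\Gamma'}v^{2\ell(g)}$.

Consider the following hypothesis.

> **(H)** The group $\Gamma$ is generated by reflections, and no $k_j$ lies in $\mathbb Q\Omega$.

In the graded case, $\Gamma$ is the stabilizer of the vector $\operatorname{Im}\lambda$ in the finite reflection group $W_{\operatorname{Re}\lambda}$. It is therefore always generated by reflections, and (H) says only that the parameters are nonzero. In the $q$-case, the second condition says that no $q^{k_j}$ is a root of unity.

**Theorem C.** *Assume* (H).

1. *The finitely many elements $\mathbf i_A=[I_A]/[\Gamma_A]$ lie in $\mathbf K$, are bar-invariant, and span $\mathbf K$ over $\mathcal Z$. They satisfy*
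$$(\mathbf i_A,\mathbf i_B)=\frac{\sum_{g\in\Gamma}v^{\deg(B,gA)}}{(1-v^2)^r\,[\Gamma_A]\,[\Gamma_B]}.\tag{3}$$
2. *We have $\pm\mathfrak S_\lambda=\{\mathbf b\in\mathbf K:\ \overline{\mathbf b}=\mathbf b,\ (\mathbf b,\mathbf b)\in1+v\mathbb Z[[v]]\}$.*
3. *The number of simple modules in $\mathcal O_\lambda$ is the rank of the matrix* (3), *indexed by types. Their characters $\mu\mapsto\dim L_\mu$ are linearly independent. They are determined by this matrix and the polynomials $[\Gamma_A]$.*

Some hypothesis is needed here. In the graded case with all $k_j=0$ and $\lambda=0$, all the simple characters are proportional.

### 2.4. Three examples in the graded case

**(i)** Let $\Phi$ be simply laced of rank at least $2$, with $k=\eta/m>0$ and $\lambda=x/m$ as in [LY3]. Then $G_\lambda$, $V$ and $V_A$ are the characteristic $p$ versions of their $G_{\underline0}$, $\mathfrak g_{\underline\eta}$ and $\mathfrak p^A_\eta$.

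**(ii)** In type $G_2$, let $\alpha$ and $\beta$ be the short and long simple roots. Take $\alpha(\lambda)=0$ and $\beta(\lambda)=k_{\rm long}$, with both parameters generic. Then $G_\lambda$ has roots $\pm\alpha$, and $V$ has only the weights $\beta$ and $\beta+3\alpha$. No such representation exists in characteristic $0$.

**(iii)** In type $C_1$, take $k_1$ irrational and $k_2=k_1+\frac12$. Let the fundamental weight take the value $k_1$ at $\lambda$. Then $G_\lambda=\mathbb G_m$ acts by scalars on a plane $V$. There are three simple modules but infinitely many nilpotent orbits. So the finiteness of orbits available in [LY3] fails for general parameters, and our proofs do not use it.

## 3. The groups and representations

**Lemma 1.**

1. *Let $b\in\Sigma_j$, $a\in S$ and $i\in\mathbb Z$. If $\bar b+i\bar a$ is a weight of $N_j$, then $b+ia\in\Sigma_j$. In particular, $\Sigma_j$ is $W$-stable and $w(\gamma_a)=\gamma_{wa}$.*
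2. *The group $G_\lambda^\circ$ is reductive with roots $\bar S_0$, and $N_{G_\lambda}(T)/T=\Gamma$. Each $\mathsf B_A$ is a Borel subgroup of $G_\lambda^\circ$.*
3. *The space $V$ is $G_\lambda$-stable. A lift of $g\in\Gamma$ carries $(\mathsf B_A,V_A)$ to $(\mathsf B_{gA},V_{gA})$.*
4. *For $y\in E$, let $V_y$ be the sum of the terms of $V$ with $b(y)<0$. It is stable under $U_{\bar a}$ whenever $a\in S_0$ and $a(y)\le0$. In particular, $V_A$ is $\mathsf B_A$-stable.*

*Proof.* Suppose there are two root lengths, and give the long roots squared length $2$. They span an even lattice $\Lambda$. If $\alpha$ is short and $i\alpha\in\Lambda$, then $2i^2/p$ is an even integer, so $p\mid i$.

Part 1 is immediate unless $S$ is twisted, $N_j=\mathfrak g/\mathfrak g_s$, and $\bar a$ is short. In that case $i\bar a\in\Lambda$. So $p\mid i$, and the constant term of $b+ia$ lies in $p\mathbb Z$.

For part 2, take non-proportional $a,a'\in S_0$. Suppose the root $i\bar a+i'\bar a'$ has nonzero coefficient in Chevalley's commutator formula for $U_{\bar a}$ and $U_{\bar a'}$. We claim that $ia+i'a'$ lies in $S$, and hence in $S_0$.

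We need only consider twisted $S$ with $i\bar a+i'\bar a'$ long. If $\bar a$ and $\bar a'$ are both long, the claim is clear. If exactly one is short, its coefficient is divisible by $p$ by the first paragraph. If both are short, the structure constant is $\pm2$ in type $B_2$ and $\pm3$ in type $G_2$. It vanishes in characteristic $p$, so this case does not occur.

Thus $\bar S_0$ is a $p$-closed root subsystem. For such a subsystem, $T$ and the corresponding root subgroups generate a connected reductive group with exactly these roots [MT, Theorem 13.6]. The group $\Gamma$ preserves $S_0$ and contains its reflections. This gives the assertions about $G_\lambda$.

If $x\in E$ is fixed by $\Gamma$, then $a(y)=\bar a(y-x)$ for all $a\in S_0$. So the roots of $\mathsf B_A$ form a positive system.

Parts 3 and 4 follow from part 1 and the inclusion $U_\alpha N_j(\beta)\subset\bigoplus_{i\ge0}N_j(\beta+i\alpha)$. Indeed, for $a\in S_0$ we have $(b+ia)(\lambda)=b(\lambda)$. If also $a(y)\le0$ and $i\ge0$, then $(b+ia)(y)\le b(y)$. ∎

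## 4. The Ext category

Let $K=\operatorname{Frac}R$. The group $\Gamma$ acts faithfully on $K$ through linear parts. An element of $K\rtimes\Gamma$ is therefore determined by the map $R\to K$ that it induces.

Let $A,B$ be adjacent alcoves, and let $a$ be the root with $a(B)<0<a(A)$. Put
$$\psi_{BA}=\begin{cases}\bar a^{\,\omega(a)}&\text{if }a\notin S_0,\\ \bar a^{\,\omega(a)}(1-s_a)&\text{if }a\in S_0.\end{cases}$$
For arbitrary $A,B$ and $g\in\Gamma$, choose a minimal gallery $gA=C_0,\dots,C_n=B$, and put
$$\psi_g=\psi_{C_nC_{n-1}}\cdots\psi_{C_1C_0}\,g.$$

**Proposition 2.** *The functor $H^*_{G_\lambda}(V,-)$ embeds each $\mathcal C_{BA}$ in $K\rtimes\Gamma$, compatibly with composition. The category $\mathcal C$ is generated by $R\subset\mathcal C_{AA}$, the elements $g\in\mathcal C_{gA,A}$, and the $\psi_{BA}$.*

*For any choice of minimal galleries, the $\psi_g$ form a left $R$-basis of $\mathcal C_{BA}$ and a left $K$-basis of $K\rtimes\Gamma$. The morphism $\psi_g$ has degree $\deg(B,gA)$.*

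*Proof.* Let $l(B,C)$ be the number of hyperplanes of $S_0$ separating $B$ from $C$. Fix $A$ and $B$, and write
$$l(g)=l(B,gA),\qquad \phi_g=\prod_{a:\ a(B)<0<a(gA)}\bar a^{\,\omega(a)}.$$

*Step 1: a geometric basis.* Put $\mathcal B=G_\lambda/\mathsf B_A$ and
$$Z=\{(h\mathsf B_A,\xi)\in\mathcal B\times V_B:\ \xi\in hV_A\}.$$
Then $X_B\times_VX_A=G_\lambda\times^{\mathsf B_B}Z$.

We use the equivariant form of [CG, §8.6]. It identifies $\mathcal C_{BA}$ with the equivariant Borel–Moore homology of this fibre product, and identifies its action on cohomology with convolution. Thus $\mathcal C_{BA}=H^T_*(Z)$ as a left $R$-module.

Explicitly, a class $z$ sends $f\in R$ to the push-forward of $c(f)\cap z$ in $H_*^T(V_B)\cong R$. Here $c(f)\in H^*_T(\mathcal B)$ is the characteristic class of $f$. The $T$-fixed points of $\mathcal B$ are indexed by $g\in\Gamma$, and $c(f)|_g=g(f)$.

Let $\zeta\in H_T^*(\mathcal B\times V_B)=H_T^*(\mathcal B)$ be Poincaré dual to the image of $z$. The localization formula on $\mathcal B$ shows that $z$ acts as
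$$\sum_{g\in\Gamma}\frac{\zeta|_g}{\operatorname{eu}(T_g\mathcal B)}\;g\ \in K\rtimes\Gamma,\tag{4}$$
where $\operatorname{eu}$ denotes the product of the $T$-weights.

The $\mathsf B_B$-orbit $\mathcal B_g$ of the fixed point $g$ is an affine space of dimension $l(g)$. Its tangent weights are the $\bar a$ with $a\in S_0$ and $a(B)<0<a(gA)$. Its preimage $Z_g\subset Z$ is a vector bundle over it, with fibre $V_B\cap V_{gA}$ at $g$. These cells pave $Z$, so the classes $z_g=[\overline{Z_g}]$ form an $R$-basis of $\mathcal C_{BA}$.

For $z=z_g$, only fixed points in $\overline{\mathcal B_g}$ contribute to (4). The variety $\overline{Z_g}$ is smooth at $(g,0)$. The coefficient of $g$ is therefore
$$\operatorname{eu}\big(V_B/(V_B\cap V_{gA})\big)\big/\operatorname{eu}(T_g\mathcal B_g).$$
A zero weight space of $V$ lies in every $V_A$ or in none, so the numerator is nonzero. The definitions of $m$ and $\omega$ now give
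$$z_g\in\mathbb C^\times\phi_g\,g+\sum_{l(g')<l(g)}K g'.\tag{5}$$
This triangularity proves that $\mathcal C_{BA}\to K\rtimes\Gamma$ is injective.

*Step 2: the generators lie in $\mathcal C$.* If $B=gA$, then (5) gives $z_g\in\mathbb C^\times g$. If $A$ and $B$ are adjacent across $a\notin S_0$, then $l(1)=0$, so $z_1\in\mathbb C^\times\psi_{BA}$.

Suppose they are adjacent across $a\in S_0$. Then $V_A\cap V_B=V_y$ for a generic point $y$ of their common face. By Lemma 1(4), this space is stable under the minimal parabolic subgroup $\mathsf P$ generated by $\mathsf B_A$ and $\mathsf B_B$. Hence $\overline{Z_1}=(\mathsf P/\mathsf B_A)\times V_y$, where $\mathsf P/\mathsf B_A\cong\mathbb P^1$. Formula (4) gives
$$z_1\in\mathbb C^\times\,\bar a^{\,m(a)}\bar a^{-1}(1-s_a)=\mathbb C^\times\psi_{BA}.$$
Consequently every $\psi_g$ lies in $\mathcal C_{BA}$.

*Step 3: the $\psi_g$ form a basis.* Consider a minimal gallery $C_0,\dots,C_n$. We claim that $\psi_{C_iC_{i-1}}\cdots\psi_{C_1C_0}$ is the product of its factors $\bar a^{\,\omega(a)}$, plus a $K$-combination of elements $u\in\Gamma$ with $l(C_i,uC_0)<l(C_i,C_0)$.

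We induct on $i$. Crossing a wall outside $S_0$ does not change $l$. If the wall belongs to $S_0$, with reflection $s$, then $C_i=sC_{i-1}$ and
$$l(C_i,C_0)=l(C_{i-1},C_0)+1,$$
$$l(C_i,uC_0)\le l(C_{i-1},uC_0)+1,\qquad l(C_i,suC_0)=l(C_{i-1},uC_0).$$
These relations give the induction step.

So $\psi_g$ also has the form (5). Expand it in the basis $(z_{g'})$ and compare the terms with maximal $l(g')$. This gives
$$\psi_g\in\mathbb C^\times z_g+\sum_{l(g')<l(g)}Rz_{g'}.$$
The basis and generation statements follow.

*Step 4: degrees.* A morphism of degree $n$ in $K\rtimes\Gamma$ has Ext-degree $n+d_A-d_B$. Sum over the roots with $a(B)<0<a(gA)$. For $\psi_g$ we have $n=2\sum\omega(a)$. Also
$$d_B-d_A=\sum\big(m(a)-m(-a)\big)=\sum\big(\omega(a)-\omega(-a)\big).$$
So the Ext-degree of $\psi_g$ is $\deg(B,gA)$. ∎

## 5. Proof of Theorem A

### Part 1

Let $\Pi=\prod_{\mu\in W\lambda}\widehat{\mathcal P}_\mu$ be the product of the completed local rings, with idempotents $1_\mu$. Let $\Pi'$ be the product of their fraction fields. Both $H$ and $\Pi$ are subalgebras of $\Pi'\rtimes W$. For $f\in\Pi$ we have
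$$\sigma_if=s_i(f)\sigma_i+\gamma_{-a_i}\big(s_i(f)-f\big).\tag{6}$$

The last term lies in $\Pi$. Indeed, if $a_i(\mu)\ne0$, then $\gamma_{-a_i}$ is regular at $\mu$. If $a_i(\mu)=0$, then $s_i$ acts on $\widehat{\mathcal P}_\mu$ as a reflection, so $\theta(-a_i)$ divides $s_i(f)-f$ there.

It follows that $\widetilde H=H\Pi$ is an algebra. By the triangularity of the $T_w$, it equals $\bigoplus_wT_w\Pi=H\otimes_{\mathcal P}\Pi$.

Let $M\in\mathcal O_\lambda$. The ring $\Pi$ acts on $M$ through the weight decomposition. Relation (6) holds on $M$: to check it on one vector, replace $f$ by an element of $\mathcal P$ that agrees with it to high order at the finitely many relevant points. So the actions of $H$ and $\Pi$ combine to an action of $\widetilde H$.

Hence $\mathcal O_\lambda$ is the category of $\widetilde H$-modules $M=\bigoplus_\mu1_\mu M$ in which each vector of $1_\mu M$ is killed by a power of the maximal ideal of $\widehat{\mathcal P}_\mu$. Equivalently, it is the category of nilpotent modules over the category $\mathcal H$ with objects $\mu\in W\lambda$ and morphism spaces $1_\nu\widetilde H1_\mu$.

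If $s_i\mu\ne\mu$, then $1_\mu\sigma_i1_\mu=-\gamma_{-a_i}1_\mu$ lies in $\widehat{\mathcal P}_\mu$. So $\mathcal H$ is generated by the rings $\widehat{\mathcal P}_\mu$ and the elements $1_{s_i\mu}\sigma_i1_\mu$.

We now index the objects by alcoves, letting $A=wA_0$ stand for $\mu=w^{-1}\lambda$. For $B=w'A_0$, transport a morphism $h$ from $A$ to $B$ to
$$w'hw^{-1}\in1_\lambda(\Pi'\rtimes W)1_\lambda=\operatorname{Frac}(\widehat R)\rtimes\Gamma.$$
Here the local coordinate $\xi\mapsto\lambda+\xi$ identifies $\widehat{\mathcal P}_\lambda$ with the completion $\widehat R$, compatibly with $\Gamma$. This gives a category $\widehat{\mathcal C}$ equivalent to $\mathcal H$.

The alcoves $A$ and $gA$ represent the same weight, and the identity of that weight becomes $g$. For $w'=ws_i$, put $a=wa_i$, so that $a(B)<0<a(A)$. Then
$$ws_i\,\sigma_i\,w^{-1}=\gamma_a(1-s_a).$$
Multiplying by $1_\lambda$ on both sides removes the term $s_a$ exactly when $a\notin S_0$. At $\lambda$, the function $\gamma_a$ is a unit of $\widehat R$ times $\bar a^{\,\omega(a)}$. So $1_{s_i\mu}\sigma_i1_\mu$ becomes a unit times $\psi_{BA}$.

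Thus $\widehat{\mathcal C}$ is generated by $\widehat R$, the elements of $\Gamma$, and the $\psi_{BA}$. The ring $\widehat R^\Gamma$ is central, and $\widehat R=\widehat R^\Gamma\otimes_{R^\Gamma}R$. Proposition 2 therefore gives
$$\widehat{\mathcal C}=\widehat R^\Gamma\otimes_{R^\Gamma}\mathcal C.$$
The categories $\widehat{\mathcal C}$ and $\mathcal C$ have the same nilpotent modules. This proves part 1. Under the equivalence, the weight space at $w^{-1}\lambda$ is the value of the functor at $wA_0$.

### Parts 2 and 3

Put $L_{\mathcal S}(A)=\operatorname{Hom}(\mathcal S,{}^p\!H(I_A))$. This is a $\mathcal C$-module, and it is nilpotent for degree reasons. By part 1, $L_{\mathcal S}=\bigoplus_{A\bmod\Gamma}L_{\mathcal S}(A)$ is an $H$-module with the stated weight spaces.

Semisimplicity gives a canonical isomorphism $\mathbb I_\lambda=\bigoplus_{\mathcal S}L_{\mathcal S}\otimes\mathcal S$. The weight spaces are finite-dimensional and $\mathfrak S_\lambda$ is finite, so part 2 follows.

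Choose a decomposition of each $I_A$ into shifted simple perverse sheaves. Then
$$\mathcal C_{BA}=\bigoplus_{\mathcal S,\mathcal S'}\operatorname{Hom}\big(L_{\mathcal S}(A),L_{\mathcal S'}(B)\big)\otimes\operatorname{Ext}^*_{G_\lambda}(\mathcal S,\mathcal S').$$
Negative Ext groups between perverse sheaves vanish. The group $\operatorname{Ext}^0(\mathcal S,\mathcal S')$ is $\mathbb C$ if $\mathcal S=\mathcal S'$, and is zero otherwise. So the terms involving $\operatorname{Ext}^{>0}$ form an ideal $\mathcal J$, and
$$(\mathcal C/\mathcal J)_{BA}=\bigoplus_{\mathcal S}\operatorname{Hom}\big(L_{\mathcal S}(A),L_{\mathcal S}(B)\big).$$
The simple $\mathcal C/\mathcal J$-modules are exactly the $L_{\mathcal S}$, and they are pairwise non-isomorphic.

It remains to show that $\mathcal J$ kills every simple nilpotent module $M$. Such a module is cyclic and $R^\Gamma$ is central, so $(R_+^\Gamma)^NM=0$ for some $N$.

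There are finitely many types, so $\mathcal J^n$ lies in degrees at least $n-n_0$, for a constant $n_0$. Each $\mathcal C_{BA}$ is finitely generated over $R^\Gamma$, by Proposition 2. Hence $\mathcal J^n\subset(R^\Gamma_+)^N\mathcal C$ for large $n$. Thus $\mathcal J^nM=0$, and simplicity gives $\mathcal JM=0$.

### Part 4

The assignment
$$A\mapsto H^*(\mathrm{pr}_A^{-1}(\xi))=\bigoplus_{\mathcal S}L_{\mathcal S}(A)\otimes H^*(\mathcal S_\xi)$$
is a nilpotent $\mathcal C$-module. The subspaces $\bigoplus_{\mathcal S}L_{\mathcal S}(A)\otimes H^{\ge n}(\mathcal S_\xi)$ form a finite filtration by submodules. The ideal $\mathcal J$ raises the filtration. So the $n$-th layer is $\bigoplus_{\mathcal S}L_{\mathcal S}\otimes H^n(\mathcal S_\xi)$. ∎

## 6. Proof of Theorem B

Put $d(\mu)=\operatorname{dist}(\rho(\mu),\overline{A_0})$. For $y\in\overline{A_0}$, let $C_y$ be the cone defined by $a_i\ge0$ for those $i$ with $a_i(y)=0$.

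The convex sets $\overline{A_0}$ and $C_y$ have the same normal cone at $y$. Condition (2) is therefore equivalent to each of the following statements:

* $y$ is the unique point of $\overline{A_0}$ nearest to $\rho(\mu)$;
* $y$ is the unique point of $C_y$ nearest to $\rho(\mu)$.

*The simple quotient.* Let $M$ be simple and $y$-tempered. Its weights lie in one $W_y$-orbit, so their images under $\rho$ have a common distance $d_0$ from $y$. Thus $d(\mu)=d_0$ for every weight $\mu$ of $M$.

Let $W^y$ be the set of minimal representatives of $W/W_y$. Then
$$\Delta=H\otimes_{H_y}M=\bigoplus_{w\in W^y}T_w\otimes M.$$
By (1), $\Delta$ is integrable. The weights of the $\mathcal P$-module $\Delta/(1\otimes M)$ are the $w\mu$, where $1\ne w\in W^y$ and $\mu$ is a weight of $M$.

For such $w$, the closed alcove $w^{-1}\overline{A_0}$ lies in $C_y$. It does not contain $y$, because $w\notin W_y$. Hence
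$$d(w\mu)=\operatorname{dist}(\rho(\mu),w^{-1}\overline{A_0})>d_0.$$
So $1\otimes M$ is exactly the sum of the weight spaces of $\Delta$ on which $d$ is minimal.

A proper submodule meets $1\otimes M$ trivially, since $M$ is simple and generates $\Delta$. It therefore lies in the sum of the other weight spaces. The sum of all proper submodules is thus proper, and $\Delta$ has a unique simple quotient $L(y,M)$.

*Uniqueness of the parameter.* The weights of $L(y,M)$ that minimize $d$ determine $y$, as their common nearest point in $\overline{A_0}$. The sum of their weight spaces is the $H_y$-module $M$.

*Exhaustion.* Let $L$ be simple and integrable. The images under $\rho$ of its weights lie in one $W$-orbit in $E$, which is closed and discrete. Choose a weight $\mu$ that minimizes $d$, and let $y$ be the point of $\overline{A_0}$ nearest to $\rho(\mu)$.

A nonzero vector of $L_\mu$ generates a finite-dimensional $H_y$-module with weights in $W_y\mu$. Let $M$ be a simple submodule of it. Every weight $\nu$ of $M$ satisfies
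$$d(\mu)\le d(\nu)\le|\rho(\nu)-y|=|\rho(\mu)-y|=d(\mu).$$
So $y$ is the point nearest to $\rho(\nu)$, and $M$ is $y$-tempered. By Frobenius reciprocity, $L\cong L(y,M)$. ∎

**Corollary.** *In the graded case, let the parameters be real and take $\rho=\operatorname{Re}$. The simple integrable modules with real weights are in bijection with the pairs $(y,\chi)$, where $y\in\overline{A_0}$ and $\chi\in\operatorname{Irr}W_y$. The bijection can be chosen so that $y$ is the point given by Theorem B.*

*Proof.* Solleveld [So] proved the following for a graded affine Hecke algebra with real parameters. Its simple tempered modules with real central character restrict to a $\mathbb Q$-basis of the rational representation ring of the Weyl group. Hence $H_y$ has exactly $|\operatorname{Irr}W_y|$ simple $y$-tempered modules with real weights. Now apply Theorem B. ∎

## 7. Proof of Theorem C

Assume (H). Then $G_\lambda$ is connected, with Weyl group $\Gamma$. Choose $\rho$ so that $\rho(k_j)\ne0$ for all $j$, and put $x=\rho(\lambda)$. Then
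$$\Gamma\text{ fixes }x,\qquad m(a)=0\ \text{ whenever }a(x)=0.\tag{7}$$
In particular, $\omega=-1$ on $S_0$.

The reduced stabilizer $\mathsf P_A$ of $V_A$ is a parabolic subgroup of $G_\lambda$ with Weyl group $\Gamma_A$. The map $\mathrm{pr}_A$ factors through the flag bundle $X_A\to G_\lambda\times^{\mathsf P_A}V_A$. So $[I_A]$ is divisible by $[\Gamma_A]$ in $\mathbf K$.

The relative hard Lefschetz theorem [BBD] gives ${}^p\!H^{-n}(I_A)\cong{}^p\!H^n(I_A)$. So $[I_A]$ and $\mathbf i_A$ are bar-invariant. It follows that $([I_A],[I_B])$ is the graded dimension of $\mathcal C_{BA}$, and Proposition 2 gives (3).

It remains, for part 1, to prove that the $\mathbf i_A$ span $\mathbf K$. We prove a version of this at every facet.

### 7.1. Local categories

Let $F$ be a facet. Let $W_F$ be its pointwise stabilizer, and put $\Gamma_F=\Gamma\cap W_F$. We also allow $F=\varnothing$, of dimension $-1$, with $W_\varnothing=W$.

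Let $\mathcal C^F$ be the subcategory of $\mathcal C$ whose objects are the alcoves with $F\subset\overline A$, and whose morphisms are
$$\mathcal C^F_{BA}=\mathcal C_{BA}\cap(K\rtimes\Gamma_F).$$
The objects correspond to the chambers of $W_F$. Write $A^F$ for the closed $W_F$-chamber containing $A$.

Minimal galleries between these alcoves cross only hyperplanes containing $F$. They are the same as minimal galleries of $W_F$-chambers. So the $\psi_g$ with $g\in\Gamma_F$ lie in $K\rtimes\Gamma_F$, and form a $K$-basis of it. Proposition 2 gives, for any choice of minimal galleries,
$$\mathcal C^F_{BA}=\bigoplus_{g\in\Gamma_F}R\,\psi_g.\tag{8}$$

Adjoin shifts, finite sums and direct summands to $\mathcal C^F$. Its graded Hom spaces are bounded below and finite-dimensional in each degree. So the resulting category is Krull–Schmidt. Its split Grothendieck group $\mathbf K^F$ is free over $\mathcal Z$ on the indecomposables up to shift. We have $\mathbf K^\varnothing=\mathbf K$.

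Put $\Gamma_A^F=\Gamma_A\cap W_F$, which is a parabolic subgroup of $\Gamma_A$. Define
$$\mathbf U^F=\sum_A\mathcal Z\,\frac{[A]}{[\Gamma_A^F]}\ \subset\ \mathbb Q(v)\otimes_{\mathcal Z}\mathbf K^F.$$
If $F\subset\overline{F'}\subset\overline A$, then $[\Gamma_A^{F'}]$ divides $[\Gamma_A^F]$. So the inclusion $\mathcal C^{F'}\subset\mathcal C^F$ maps $\mathbf U^{F'}$ into $\mathbf U^F$.

**Proposition 3.** *For every $F$ we have $\mathbf K^F\subset\mathbf U^F$.*

*Proof.* We use descending induction on $\dim F$. Call an object $A$ *good* if the classes of all its indecomposable summands lie in $\mathbf U^F$. We must show that every $A$ is good.

Put $\delta(A)=\operatorname{dist}(x,A^F)$. Let $D$ be the distance from $x$ to the fixed subspace of $W_F$, with $D=\infty$ when $F=\varnothing$. Then $\delta(A)\le D$.

*Step 1: if $D=0$, every $A$ is good.* This includes the base case, in which $F$ is an alcove.

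Every root vanishing on $F$ now vanishes at $x$, so it has $m=0$ by (7). Hence $\Gamma_A^F=\Gamma_F$. Also $\psi_g\in\mathcal C^F_{AA}$ has degree $-2\ell(g)$, where $\ell$ is the length in the reflection group $\Gamma_F$ relative to $A$.

By Chevalley's theorem, $R$ is free over $R^{\Gamma_F}$ of graded rank $\sum_{g\in\Gamma_F}v^{2\ell(g)}$. By (8), the two sides of the inclusion
$$\mathcal C^F_{AA}\subset\operatorname{End}_{R^{\Gamma_F}}(R)$$
have the same graded dimension, so they are equal. The right side is a graded matrix algebra over $R^{\Gamma_F}$. Thus $[A]=[\Gamma_F]\,[Q]$ for an indecomposable $Q$, and $A$ is good.

*Step 2: if $\delta(A)<D$, then $A$ is good.* There are finitely many values of $\delta$ below any bound, so we may induct on $\delta(A)$.

Let $z$ be the point of $A^F$ nearest to $x$. It is not fixed by $W_F$. Its stabilizer in $W_F$ is generated by the reflections in the walls of $A^F$ containing it. So this stabilizer equals $W_{F'}$ for a face $F'\ne F$ of $A$ with $F\subset\overline{F'}$.

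Let $\mathcal I$ be the ideal of $\mathcal C^F$ generated by the identities of the objects $C$ with $\delta(C)<\delta(A)$. We claim that
$$\mathcal C^F_{AA}=\mathcal C^{F'}_{AA}+\mathcal I_{AA}.\tag{9}$$

Take $g\in\Gamma_F\setminus\Gamma_{F'}$. The points $z$ and $gz$ are distinct, and both have distance $\delta(A)$ from $x$. Their midpoint is therefore strictly closer to $x$.

Join an interior point of $gA^F$ near $gz$ to an interior point of $A^F$ near $z$ by a generic segment. The segment defines a minimal gallery, which passes through some $C$ with $\delta(C)<\delta(A)$. For this gallery, $\psi_g\in\mathcal I$. Now (9) follows from (8).

Let $Q$ be an indecomposable summand of $A$ in $\mathcal C^{F'}$. By the induction on $F$, its class in $\mathbf K^F$ lies in $\mathbf U^F$. By (9), its degree-zero endomorphism ring in $\mathcal C^F/\mathcal I$ is a quotient of a local ring. So at most one indecomposable summand of $Q$ in $\mathcal C^F$, counted with multiplicity, is nonzero modulo $\mathcal I$.

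Every other summand is a shifted summand of some $C$ with $\delta(C)<\delta(A)$. Its class lies in $\mathbf U^F$ by the induction on $\delta$. Subtracting these classes from $[Q]$ shows that the remaining summand, if there is one, also has class in $\mathbf U^F$. Thus $A$ is good.

This settles the case $F=\varnothing$ once the proposition is known for nonempty facets.

*Step 3: if $0<D<\infty$, every $A$ is good.* Let $A^-$ be the object on which every root vanishing on $F$ has the sign opposite to its sign on $A$.

Let $\iota$ be the anti-involution of $K\rtimes\Gamma_F$ that fixes $K$ and sends $g$ to $\det(g)g^{-1}$. It fixes $\bar a^{-1}(1-s_a)$. Since $\omega=-1$ on $S_0$, we get
$$\iota(\psi_{BA})=\psi_{A^-B^-},$$
and these two morphisms have the same degree. By (8), $\iota$ defines a graded anti-equivalence of $\mathcal C^F$ sending $A$ to $A^-$.

For $g\in\Gamma_F$, the hyperplanes separating $A$ from $gA$ are those separating $A^-$ from $gA^-$. Hence $\Gamma^F_{A^-}=\Gamma^F_A$. The involution induced by $\iota$ on $\mathbf K^F$ inverts $v$, and the polynomials $[\Gamma_A^F]$ are bar-invariant. So it preserves $\mathbf U^F$, and $A$ is good if and only if $A^-$ is good.

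By Step 2, it now suffices to exclude $\delta(A)=\delta(A^-)=D$. Take as origin the orthogonal projection of $x$ onto the fixed subspace of $W_F$. Then $|x|=D$ and $(A^-)^F=-A^F$.

The equality $\delta(A)=D$ says that $\langle x,\xi\rangle\le0$ for all $\xi\in A^F$. If the same holds for $-A^F$, then $x$ is orthogonal to a set with nonempty interior. This forces $x=0$, contradicting $D>0$. ∎

Taking $F=\varnothing$ completes the proof of part 1.

### 7.2. Parts 2 and 3

The matrix $\big((\mathcal S,\mathcal S')\big)$ is congruent to the identity modulo $v$. Let $\mathbf b=\sum c_{\mathcal S}\mathcal S$ be nonzero and bar-invariant. Let $v^{-n}$ be the lowest power occurring in any $c_{\mathcal S}$. Bar-invariance gives $n\ge0$.

The lowest term of $(\mathbf b,\mathbf b)$ is $v^{-2n}$ times the sum of the squares of the coefficients of $v^{-n}$ in the $c_{\mathcal S}$. It equals $1$ exactly when $\mathbf b=\pm\mathcal S$ for some $\mathcal S$. This proves part 2.

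The form is nondegenerate and the $\mathbf i_A$ span $\mathbf K$. So the rank of (3) is $|\mathfrak S_\lambda|$, which is the number of simple modules by Theorem A.

For the same reason, $\mathbf K$ is the free $\mathcal Z$-module on the types, modulo the radical of the form (3). Its bar involution is the one fixing these generators. Part 2 then determines the basis $\mathfrak S_\lambda$ up to signs. The signs are fixed by positivity in the expansions
$$\mathbf i_A=\sum_{\mathcal S}c_{A,\mathcal S}(v)\,\mathcal S,\qquad c_{A,\mathcal S}\in\mathbb N[v^{\pm1}].$$
Theorem A now gives the character formula
$$\dim(L_{\mathcal S})_{w^{-1}\lambda}=|\Gamma_{wA_0}|\cdot c_{wA_0,\mathcal S}(1).$$

Finally, the matrix $(c_{A,\mathcal S})$ has a left inverse over $\mathcal Z$, because the $\mathbf i_A$ span $\mathbf K$. It still has one at $v=1$. So the simple characters are linearly independent. ∎
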